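\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\p{\partial}
\def\eps{\varepsilon}
\def\bff{\mathbf f}
\def\bfv{\mathbf v}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\newcommand{\jap}[1]{\langle #1\rangle}

\title[Non-uniqueness for connections]{Non-uniqueness for Hermitian connections in linear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen, Lassas, Oksanen and Paternain proved that, when $\kappa\ne0$, the local source-to-solution map of $\Box_A\phi+\kappa|\phi|^2\phi=f$ in Minkowski space determines the Hermitian connection $A$ up to gauge in a causal diamond. They left the case $\kappa=0$ open. We settle it: uniqueness holds if and only if $\kappa\neq0$. For the linear equation we construct an infinite dimensional family of smooth, inequivalent connections with the same data. The same non-uniqueness holds for real potentials, and it yields non-isometric Lorentzian metrics with the same data. The proof cancels a reflection operator exactly, by infinitely many oscillating layers that transmit signals along light rays missing the observer.
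\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An observer who sends out waves and records what returns can learn about the medium only inside a causal diamond. For many non-linear wave equations, such local measurements are known to determine smooth, time-dependent coefficients in the whole diamond. The proofs use new waves created by non-linear interaction. This raises a basic question: is the non-linearity needed, or is the same information already contained in the linear response?

For Hermitian connections the question was left open by Chen, Lassas, Oksanen and Paternain \cite{CLOP}. We show that the non-linearity is needed. The linear response does not determine the curvature at any point outside the closure of the set where the measurements are made.

\subsection{Formulation of the inverse problem}

Write $x=(t,x')\in\R^{1+3}$. A Hermitian connection on $\R^{1+3}\times\C^n$ is a smooth one-form $A$ with skew-Hermitian coefficients. Its curvature is $F_A=dA+A\wedge A$, and its wave operator is
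\[
\Box_A=(\p_t+A_0)^2-\sum_{j=1}^3(\p_{x^j}+A_j)^2 .
\]
Fix $\epsilon_0>0$, let $J^\pm$ denote the causal future and past, and set
\[
\mho=(0,1)\times\{|x'|<\epsilon_0\},\qquad \mathbb D=J^+(\mho)\cap J^-(\mho).
\]
For small $f\in C_0^4(\mho;\C^n)$ the source-to-solution map is $L_Af=\phi|_\mho$, where
\begin{equation}\label{eq:wave}
\Box_A\phi+\kappa|\phi|^2\phi=f,\qquad \phi|_{t<0}=0 .
\end{equation}
We call $A$ and $B$ gauge equivalent in $\mathbb D$ if $B=\mathbf u^{-1}d\mathbf u+\mathbf u^{-1}A\mathbf u$ there, for a smooth $\mathbf u:\mathbb D\to U(n)$ with $\mathbf u|_\mho=\id$. Theorem 1 of \cite{CLOP} states that if $\kappa\ne0$ and $L_A=L_B$, then $A$ and $B$ are gauge equivalent in $\mathbb D$. Our main result turns this into an equivalence.

\begin{theorem}\label{thm:main}
Let $n\ge1$, $\epsilon_0>0$ and $\kappa\in\R$. The map $L_A$ determines every Hermitian connection $A$ up to gauge in $\mathbb D$ if and only if $\kappa\ne0$.

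More precisely, let $\kappa=0$ and $x_0\in\mathbb D\setminus\overline\mho$. There are smooth, compactly supported Hermitian connections $A$ and $B$, vanishing in $\mho$ and arbitrarily small in $C^\infty$, such that $L_A=L_B$, $B=0$ near $x_0$, and $F_A(x_0)\neq0$.
\end{theorem}

The statement is optimal as regards $x_0$, since $L_A=L_B$ implies $A=B$ in $\mho$ by the equation. We deduce it from a result in which the observer controls any bounded part of a half-space. Write $x=(Y,s)$, where $Y=(t,y)\in\R^{1+2}$ and $s\in\R$, and put
\[
\mathcal O_R=\{|t|+|y|<R,\ s<0\}.
\]
With $\imath=\sqrt{-1}$ and a real function $V$, we consider the operators
\begin{equation}\label{eq:ops}
\mathcal P_V=(\p_t+\imath V)^2-\Delta\qquad\text{and}\qquad \mathcal P_V=\Box+V .
\end{equation}
The first is $\Box_A$ for $A=\imath V\,dt$.

\begin{theorem}\label{thm:half}
Let $\mathcal P_V$ be either of the operators in \eqref{eq:ops}. Let $R\ge1$ and $s_0>0$, and let $\mathcal U$ be a neighbourhood of zero in $C^\infty(\R^{1+3})$. There are $\eps_*>0$ and a real $U\in C_0^\infty\cap\mathcal U$, supported in $\{0\le s\le s_0\}$, with the following property.

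Suppose that $q$ is real, is supported in $\{|x|\le R,\ s\ge s_0\}$, and satisfies
\[
|\p^\gamma q|\le\eps_*R^{|\gamma|}(|\gamma|!)^2\quad\text{for all }\gamma .
\]
Then there is a real $V\in C_0^\infty\cap\mathcal U$, supported in $\{s\ge0\}$ and equal to $q$ in $\{s\ge s_0\}$, such that for every $f\in C_0^\infty(\mathcal O_R)$ the retarded solutions of $\mathcal P_V\phi=f$ and $\mathcal P_U\phi=f$ coincide in $\mathcal O_R$.
\end{theorem}

Note that $U$ does not depend on $q$. Thus an infinite dimensional family of coefficients has the same data. There is also a consequence for the leading order terms.

\begin{corollary}\label{cor:metric}
There are smooth metrics $g_1,g_2$ on $\mathbb D$, conformal to the Minkowski metric and equal in $\mho$, such that $\Box_{g_1}$ and $\Box_{g_2}$ have the same source-to-solution map on $\mho$, while no isometry $(\mathbb D,g_1)\to(\mathbb D,g_2)$ restricts to the identity on $\mho$.
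\end{corollary}

\subsection{Comparison with previous literature}

The use of non-linear interactions in this setting goes back to Kurylev, Lassas and Uhlmann \cite{KLU}. The theorem of \cite{CLOP} has been extended to the Yang--Mills--Higgs system \cite{CLOP2} and, by Oksanen and Zhang \cite{OZ}, to all globally hyperbolic manifolds. Potentials are recovered in \cite{FO} and general analytic non-linearities in \cite{CLZ}. All these results require a non-linear term.

For linear equations, local data determine time-independent connections \cite{KOP}, and scalar coefficients that are analytic in time \cite{Eskin}. Both results rest on Tataru's unique continuation theorem \cite{Tataru}. For merely smooth time dependence there are uniqueness results such as \cite{AFO,ORS}, but they use waves that cross the unknown region and are recorded on the other side. The counterexamples of Oksanen and Sarkkinen \cite{OS} hide a perturbation in a region that waves cannot reach or cannot leave. Those of Liimatainen and Oksanen \cite{LO} use a conformal invariance, with sources and receivers on disjoint sets. In Theorem \ref{thm:main} the sources and receivers occupy the same set, and the connections differ in the interior of the diamond.

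The closest antecedent of our method is the failure of unique continuation proved by Alinhac \cite{Alinhac} and by Alinhac and Baouendi \cite{AB}; see also \cite{LLZ}. From these works we borrow the idea of layers of increasing frequency accumulating at a hypersurface. They construct one solution that vanishes on one side, whereas we have to match the responses to all sources at once. Cancelling a slow error by products of fast oscillations, and iterating, is an idea of Nash \cite{Nash}.

Let us describe one layer. An oscillating coefficient converts a small part of the incident wave into a wave of very high frequency, travelling parallel to the plane $s=0$. This wave is redirected twice, as by Bragg mirrors, and is then converted back to low frequency at a prescribed later point. We call such a device a relay. Many relays, tuned to different frequencies, together act as a prescribed causal integral operator. We choose this operator so that it cancels the difference of the reflections from the deeper layers. The iteration converges in $C^\infty$ because the tuning frequencies do not appear in the new error. This is Proposition \ref{prop:low} below.

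\subsection{The order of linearization}

For the equation $\Box_A\phi+\kappa\phi^d=f$ with $n=1$ and $d\ge2$, it is argued in \cite[Section 1.4]{CLOP} that one has to linearize at least $\max\{3,d\}$ times in order to find $A$. The derivatives of the source-to-solution map at $f=0$ of orders $2,\dots,d-1$ vanish, and the first derivative is the linear map. Hence Theorem \ref{thm:main} proves that no method using fewer than $d$ derivatives can succeed. In the same way, the three-fold linearization of \eqref{eq:wave} used in \cite{CLOP} has the least possible order.

We do not decide whether one can take $U=0$ in Theorem \ref{thm:half}, nor whether the linear data determine the conformal class of a metric.

\subsection{Outline of the paper}

Section \ref{sec:prelim} introduces the reflection operator. Section \ref{sec:low} shows that, for the coefficients that we use, it is concentrated at low frequencies. Section \ref{sec:layer} constructs one layer, and Section \ref{sec:end} completes the proofs.

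\section{Preliminaries}\label{sec:prelim}

Until Section \ref{sec:end}, $\mathcal P_V$ is the first operator in \eqref{eq:ops}. The variables dual to $(t,y,s)$ are $\zeta=(\tau,\eta,\sigma)$. We call $\zeta'=(\tau,\eta)$ the tangential frequency and put $\xi=|(\eta,\sigma)|$. The spectrum of a function is the support of its Fourier transform. Constants $C,c>0$ depend only on $R$.

\subsection{Direct problem}

Let $T=\p_t+1$. Then $e^{-t}\mathcal P_Ve^t=P_0+W_V$, where
\[
P_0=T^2-\Delta,\qquad W_V=\imath(VT+TV)-V^2 .
\]
The symbol $p(\zeta)=(1+\imath(\tau-\xi))(1+\imath(\tau+\xi))$ of $P_0$ satisfies
\begin{equation}\label{eq:p}
|p(\zeta)|\ge\jap\zeta,\qquad |p(\zeta)|\ge\big||\tau|-\xi\big|\,|\zeta| .
\end{equation}
Let $\mathcal H^\pm=L^2(\R_s;H^{\pm1/2}(\R^3_Y))$. The Fourier multiplier $G_0$ with symbol $1/p$ maps $\mathcal H^-$ to $\mathcal H^+$ with norm at most one. On the unit ball of $C^1$, the map $V\mapsto W_V$ is Lipschitz with values in the bounded operators $\mathcal H^+\to\mathcal H^-$. Hence
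\[
G_V=\sum_{j\ge0}(-G_0W_V)^jG_0:\mathcal H^-\to\mathcal H^+
\]
converges for $V$ small in $C^1$, and it depends continuously on $V$. The retarded solution of $\mathcal P_V\phi=f$ is $e^tG_Ve^{-t}f$.

Let $N=((1+\imath\tau)^2+|\eta|^2)^{1/2}$ with $\Re N>0$. We use the same letter for the multiplier in $Y$. Then
\begin{equation}\label{eq:N}
\Re N\ge1,\qquad \Re N\,\Im N=\tau,\qquad |N|\Re N\ge c\jap{\zeta'} .
\end{equation}
Indeed, $|N|^4=(1+\tau^2-|\eta|^2)^2+4|\eta|^2$ and $2(\Re N)^2=|N|^2+1-\tau^2+|\eta|^2$ give the first relation. The third follows from the first two when $|\eta|\le2|\tau|$, and from $(\Re N)^2\ge1-\tau^2+|\eta|^2$ otherwise. As $p=N^2+\sigma^2$, the kernel of $G_0$ in the variable $s$ is $(2N)^{-1}e^{-|s-\tilde s|N}$.

We call an operator \emph{causal} if the $Y$-support of its output lies in the causal future, in $\R^{1+2}$, of the $Y$-support of its input. The operators $G_0$, $W_V$ and $G_V$ are causal. So are the powers of $N$, whose kernels are $e^{-t}$ times the Riesz distributions, which are supported in the forward cone \cite{Riesz}. Differentiating the kernel of $G_0$ in $s$ shows that
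\begin{equation}\label{eq:delay}
\text{the convolution kernel of $e^{-sN}$ is supported in }\{t\ge(|y|^2+s^2)^{1/2}\},\quad s>0 .
\end{equation}
For a double cone $D=\{|t|+|y|\le\mathrm{const}\}$, write $\|Q\|_D$ for the norm of $1_DQ1_D$ on $L^2(\R^3)$. Since $D=J^+(D)\cap J^-(D)$, causal operators satisfy
\begin{equation}\label{eq:insert}
1_DQ_1\varphi Q_21_D=1_DQ_1Q_21_D .
\end{equation}
Here $\varphi=1_D$ if the intermediate space is $L^2$, or $\varphi$ is a smooth cutoff equal to one near $D$.

\subsection{The reflection operator}

For $a\in\R$ define
\begin{align*}
(E^\pm_af)(s)&=1_{\pm(s-a)>0}\,(2N)^{-1/2}e^{-|s-a|N}f,\\
\tilde E_a^\pm F&=\int_{\pm(s-a)>0}(2N)^{-1/2}e^{-|s-a|N}F(s)\,ds .
\end{align*}
By \eqref{eq:N}, the causal operators $E_a^\pm:L^2(\R^3)\to\mathcal H^+$ and $\tilde E_a^\pm:\mathcal H^-\to L^2(\R^3)$ are bounded. If $V$ is small in $C^1$ and supported in $\{s>a\}$, its \emph{reflection operator} is
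\begin{equation}\label{eq:r}
r_V(a)=-\sum_{j\ge0}\tilde E_a^+W_V(-G_0W_V)^jE_a^+ .
\end{equation}
It is causal, and its norm on $L^2(\R^3)$ is at most $C\|V\|_{C^1}$. The formula for the kernel of $G_0$ gives
\begin{align}
r_V(s)&=e^{-(a-s)N}r_V(a)e^{-(a-s)N}\qquad\text{for }s<a,\label{eq:shift}\\
G_V&=G_0+E_a^-r_V(a)\tilde E_a^-\qquad\text{between functions on }\{s<a\}.\label{eq:GV}
\end{align}
Fix $a'<a$, write $r=r_V(a)$, and define
\begin{equation}\label{eq:GH}
G=G_0+E_a^-r\tilde E_a^-,\quad H=E^+_{a'}+E_a^-re^{-(a-a')N},\quad \tilde H=\tilde E^+_{a'}+e^{-(a-a')N}r\tilde E_a^- .
\end{equation}
In the slab $a'<s<a$ we have $(Hf)(s)=H(s)f$ and $\tilde HF=\int\tilde H(s)F(s)\,ds$, where
\begin{equation}\label{eq:Hs}
H(s)=(2N)^{-1/2}(1+r_V(s))e^{-(s-a')N},\quad \tilde H(s)=e^{-(s-a')N}(1+r_V(s))(2N)^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:add}
Let $V,U$ be supported in $\{s>a\}$ and $Z$ in $\{a'<s<a\}$, all small in $C^1$. Then
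\begin{equation}\label{eq:add}
r_{V+Z}(a')=r_V(a')-\sum_{j\ge0}\tilde HW_Z(-GW_Z)^jH .
\end{equation}
Moreover, for each double cone $D$,
\begin{equation}\label{eq:lip}
\big\|r_{V+Z}(a')-r_{U+Z}(a')-(r_V(a')-r_U(a'))\big\|_D\le C\|Z\|_{C^1}\|r_V(a)-r_U(a)\|_D .
\end{equation}
\end{lemma}

\begin{proof}
We have $W_{V+Z}=W_V+W_Z$. Insert this in \eqref{eq:r} and group the terms by the occurrences of $W_Z$. The strings between two occurrences sum to $G_V$. Those at the two ends sum to $(1-G_VW_V)E^+_{a'}$ and $\tilde E^+_{a'}(1-W_VG_V)$. In the slab these three operators equal $G$, $H$ and $\tilde H$, which proves \eqref{eq:add}.

The series in \eqref{eq:add} depends on $V$ only through $r$. By telescoping, the operator on the left of \eqref{eq:lip} is a sum of terms $Q_1(r_V(a)-r_U(a))Q_2$ with causal $Q_1,Q_2$ and $\sum\|Q_1\|\|Q_2\|\le C\|Z\|_{C^1}$. Now use \eqref{eq:insert}.
\end{proof}

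\subsection{Notations for Gevrey estimates}

For $k\in\mathbb N$ set
\begin{gather*}
a_k=\frac1k,\qquad \delta_k=\frac{a_k-a_{k+1}}3,\qquad D_k=\{|t|+|y|\le R+1/k\},\\
\Lambda_k=e^{k^{3/2}},\qquad \Omega_k=k^{41}\Lambda_k,\qquad \eps_k=e^{-k^2}.
\end{gather*}
We always assume that $k$ is large in terms of $R$. For each fixed $C$ and large $k$,
\begin{equation}\label{eq:scales}
k^C\Lambda_k\le\Lambda_{k+1},\qquad k^C\Lambda_{k+1}\le\Lambda_k^2,\qquad \Lambda_k^C\le\eps_k^{-1/20}.
\end{equation}
A quantity is \emph{negligible} if it is $O(e^{-ck^3})$. This property survives multiplication by $\Lambda_k^C$. We write $Q\simeq Q'$ if the norm of $Q-Q'$ is negligible. The projection onto the tangential frequencies $|\zeta'|\le\Omega$ is denoted by $\Pi_\Omega$.

A function $F$, possibly with values in a Banach space, is of \emph{type} $(S,\lambda)$, where $\lambda\ge1$, if
\[
|\p^\gamma F|\le S\lambda^{|\gamma|}(|\gamma|!)^2\quad\text{for all }\gamma .
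\]
A product of functions of types $(S_1,\lambda_1)$ and $(S_2,\lambda_2)$ is of type $(S_1S_2,\lambda_1+\lambda_2)$. Cutoffs and partitions of unity at a scale $\rho\le1$ can be chosen real and of type $(C,C/\rho)$, and we always choose them so. If $F$ is of type $(S,\lambda)$ and supported in a ball of radius $C$, repeated integration by parts gives
\begin{equation}\label{eq:decay}
|\hat F(\zeta)|\le CSe^{-c(|\zeta|/\lambda)^{1/2}} .
\end{equation}
Let $F^\flat$ be obtained by restricting $\hat F$ to $|\zeta|\le k^6\lambda$. If $\lambda\le\Lambda_k^2$, it follows that
\begin{equation}\label{eq:flat}
\|F-F^\flat\|_{C^1}\le CSe^{-ck^3}.
\end{equation}

\section{Microlocal analysis of the reflection operator}\label{sec:low}

Our coefficients will consist of separated pieces, each oscillating rapidly in a single tangential direction that is not timelike.

\begin{definition}\label{def:piece}
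A \emph{piece of level $j$} is a finite sum
\[
v=\sum_g\Re\big(b_ge^{\imath\alpha_g\bff\cdot Y}\big),\qquad \alpha_g\in\R,
\]
where $b_g$ is of type $(S_g,\Lambda_j)$ and supported in $\{|x|\le4R+20\}$. The covector $\bff\in\R^{1+2}$ does not depend on $g$, has length at most $2$, and either is lightlike or has zero time component. The \emph{weight} of the piece is $w(v)=\sum_g(\Lambda_j+|\alpha_g|)S_g$.

The class $\mathcal A_k$ consists of the finite sums of pieces of levels at most $k$ whose supports lie in $\{s\ge a_k+\delta_k\}$ at mutual distances at least $\Lambda_k^{-1}$, and whose total weight is at most $w_0$.
\end{definition}

Here $w_0>0$ is a small constant. Since $\|v\|_{C^1}\le Cw(v)$, we may assume that $\|r_V(a_k)\|\le1/4$ for $V\in\mathcal A_k$. The point of the following result is that $\Omega_k$ does not depend on the frequencies $\alpha_g$.

\begin{proposition}\label{prop:low}
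Uniformly for $V\in\mathcal A_k$, we have $r_V(a_k)\simeq\Pi_{\Omega_k}r_V(a_k)\Pi_{\Omega_k}$.
\end{proposition}

\subsection{A lemma on lightlike covectors}

Let $\Gamma=\{|\tau|=\xi\}$. The lemma says that a piece cannot turn around a wave of high frequency that is transversal to the planes $s=\mathrm{const}$.

\begin{lemma}\label{lem:cone}
Let $\bff$ be as in Definition \ref{def:piece}, $0<\theta\le1$ and $\varrho>0$. Let $\zeta,\tilde\zeta\in\Gamma$, and suppose that $\tilde\zeta-\zeta$ is within distance $\varrho$ of the line $\R(\bff,0)$. If $|\sigma|\ge\theta|\tau|$ and $\theta^2|\tau|\ge6\varrho$, then
\[
|\tilde\sigma-\sigma|\le\varrho,\qquad |\tilde\tau-\tau|\le8\theta^{-2}\varrho .
\]
\end{lemma}

\begin{proof}
Only the second bound with lightlike $\bff$ needs a proof. After rescaling, $\bff=(1,-\omega)$ with $|\omega|=1$. Write $\tilde\zeta-z=\zeta+\alpha(\bff,0)$ with $|z|\le\varrho$, and evaluate the form $\tau^2-\xi^2$ on both sides. This gives
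\[
2|\alpha|\,|\tau+\omega\cdot\eta|\le2|\tilde\zeta|\varrho+\varrho^2\le2\sqrt2\,(|\tau|+|\alpha|)\varrho+3\varrho^2 .
\]
On the other hand, $|\tau+\omega\cdot\eta|\ge|\tau|-|\eta|\ge\sigma^2/(2|\tau|)\ge\theta^2|\tau|/2$. Using $\varrho\le\theta^2|\tau|/6$ we get $|\alpha|\le7\theta^{-2}\varrho$. Finally, $|\tilde\tau-\tau|\le|\alpha|+\varrho$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:low}}

We drop the index $k$ from $a$, $\delta$ and $\Lambda$. The pieces have disjoint supports, so $W_V=\sum_vW_v$, and $r_V(a)$ is a sum of terms
\begin{equation}\label{eq:word}
\pm\tilde E_a^+W_{v_j}G_0\cdots G_0W_{v_0}E_a^+ .
\end{equation}
We first replace the factors by operators with restricted spectra. Fix $\chi_0$ of type $(C,C)$ on $\R$, with $\chi_0(u)=0$ for $u\le1/2$ and $\chi_0(u)=1$ for $u\ge1$. Integration by parts shows that
\begin{equation}\label{eq:Phi}
\Phi(z)=\int\chi_0'(u)e^{-zu}du\quad\text{satisfies}\quad|\Phi(z)|+|\Phi'(z)|\le Ce^{-c|z|^{1/2}},\quad\Re z\ge0 .
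\end{equation}

\emph{Propagation between different pieces.} Causally related points of different pieces are separated in time by more than $1/(2\Lambda)$. Between different pieces we may therefore multiply the convolution kernel of $G_0$ by $\chi_0(2\Lambda t)$. The new symbol is
\[
\int\chi_0(2\Lambda t)e^{-(1+\imath\tau)t}\,\frac{\sin t\xi}{\xi}\,dt=\frac{\varphi(\tau-\xi)-\varphi(\tau+\xi)}{2\imath\xi},\qquad\varphi(u)=\frac{\Phi((1+\imath u)/(2\Lambda))}{1+\imath u}.
\]
The integral is $O(\jap\xi^{-1})$. It is also $O(\jap\tau^{-1})$ by one integration by parts, as the $t$-derivative of $\chi_0(2\Lambda t)\sin(t\xi)/\xi$ is bounded uniformly. Thus it is $O(\jap\zeta^{-1})$.

Where $||\tau|-\xi|>k^6\Lambda$, the symbol is $O(e^{-ck^3}\jap\zeta^{-1})$. This follows from \eqref{eq:Phi}, directly if $\xi\ge|\tau|/2$, and by the mean value theorem otherwise. So we may restrict the symbol to
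\begin{equation}\label{eq:shell}
\big||\tau|-\xi\big|\le k^6\Lambda,
\end{equation}
with a negligible error as an operator $\mathcal H^-\to\mathcal H^+$.

\emph{The two ends.} We may multiply $E_a^+f$ by $\chi_0((s-a)/\delta)$. The Fourier transform of the product is
\[
e^{-\imath a\sigma}(2N)^{-1/2}\,\frac{\Phi(\delta(N+\imath\sigma))}{N+\imath\sigma}\,\hat f(\zeta').
\]
We have $\int|N+\imath\sigma|^{-2}d\sigma=\pi/\Re N$ and $\delta\ge1/(6k^2)$. By \eqref{eq:N} and \eqref{eq:Phi}, restricting to $|N+\imath\sigma|\le k^8$ causes a negligible error as an operator $L^2\to\mathcal H^+$. In the same way we restrict $\tilde E_a^+$ to $|N-\imath\sigma|\le k^8$.

\emph{The pieces.} Regard each $b_g$ as being of type $(S_g,\Lambda)$, and replace it by $b_g^\flat$. By \eqref{eq:flat}, this changes $W_v$ by $O(e^{-ck^3}w(v))$. The new operator shifts frequencies by vectors within $2k^6\Lambda$ of the line $\R(\bff,0)$.

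Before and after these changes, the norms of the terms \eqref{eq:word} with a given $j$ sum to at most $(Cw_0)^{j+1}$. We fix $w_0$ so that $Cw_0\le1/2$. Then the terms with $j>k^3$ are negligible, and so is the total error caused by the changes. It remains to show that a modified term with $j\le k^3$ connects only tangential frequencies of size at most $\Omega_k$.

Follow a frequency through such a term. Record it at the start, at each passage between different pieces, and at the end. At the two ends $|N\pm\imath\sigma|\le k^8$, with the upper sign at the start. Hence $|p(\zeta)|\le k^8(k^8+2|\zeta|)$ there, and \eqref{eq:p} gives $||\tau|-\xi|\le3k^8$. So \eqref{eq:shell} holds at all the recorded points. Also $\Re N\le k^8$ at the ends, and \eqref{eq:N} gives $\mp\sigma\sgn\tau\ge k^{-8}|\tau|-k^8$.

Move each recorded point to $\Gamma$ by changing $|\tau|$ to $\xi$, and put $\varrho=k^{10}\Lambda$. We obtain $\zeta_0,\dots,\zeta_l\in\Gamma$, with $l\le k^3+1$, such that each $\zeta_i-\zeta_{i-1}$ is within $\varrho$ of a line as in Lemma \ref{lem:cone}, and
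\begin{equation}\label{eq:ends}
-\sigma_0\sgn\tau_0\ge k^{-8}|\tau_0|-\varrho,\qquad\sigma_l\sgn\tau_l\ge k^{-8}|\tau_l|-\varrho .
\end{equation}
Suppose that $|\tau_0|\ge k^{30}\varrho$. Apply Lemma \ref{lem:cone} repeatedly with $\theta=k^{-8}/4$. By induction, $\tau_i$ and $\sigma_i$ differ from $\tau_0$ and $\sigma_0$ by at most $128\,i\,k^{16}\varrho\le k^{-10}|\tau_0|$, and this keeps the hypotheses of the lemma valid. Consequently
\[
\sigma_l\sgn\tau_l\le-k^{-8}|\tau_0|/2<-\varrho,
\]
contradicting \eqref{eq:ends}. Therefore $|\tau_0|<k^{30}\varrho$. Reversing the chain gives $|\tau_l|<k^{30}\varrho$. So the initial and final tangential frequencies have size at most $2k^{40}\Lambda\le\Omega_k$. \qed

\section{Cancellation of the reflection by a layer}\label{sec:layer}

In this section we prove the inductive step.

\begin{proposition}\label{prop:step}
For every large $k$ there is a real function $I_k$, depending only on $k$ and $R$, with the following property. Let $V,U\in\mathcal A_k$ have total weights at most $w_0/2$, and suppose that
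\[
\|r_V(a_k)-r_U(a_k)\|_{D_k}\le\eps_k .
\]
Then there is a real function $Z_k$ such that
\begin{enumerate}
\item[(i)] $V+I_k+Z_k$ and $U+I_k$ belong to $\mathcal A_{k+1}$, and the new pieces have total weight at most $\eps_k^{1/20}$;
\item[(ii)] $I_k$ and $Z_k$ are supported in $\{a_{k+1}<s<a_k\}$, and for all $j\ge0$ their $C^j$ norms are at most $C_j\Lambda_k^{C(j+1)}\eps_k^{1/10}$;
\item[(iii)] $\|r_{V+I_k+Z_k}(a_{k+1})-r_{U+I_k}(a_{k+1})\|_{D_{k+1}}\le\eps_{k+1}$.
\end{enumerate}
\end{proposition}

We drop the index $k$ and write
\[
a'=a_{k+1},\qquad\mathcal S=[a'+\delta,a-\delta],\qquad\Pi'=\Pi_{\Omega_{k+1}},\qquad\mu=\eps^{1/10}.
\]
The operators $G$, $H$, $\tilde H$ are those in \eqref{eq:GH}, with $r=r_V(a)$. By Proposition \ref{prop:low}, $r\simeq r^\flat:=\Pi_\Omega r\Pi_\Omega$.

\subsection{The operator to be imitated}

Let $0\le\chi\le1$ be a cutoff at scale $\delta$, supported in $D_k$ and equal to one near $D_{k+1}$. The operator $\mathcal E=\chi(r_V(a)-r_U(a))\chi$ is causal and has norm at most $\eps$. By Proposition \ref{prop:low} and \eqref{eq:flat}, $\mathcal E\simeq\mathcal E^\flat:=\Pi_{2\Omega}\mathcal E\Pi_{2\Omega}$. For $s\in\mathcal S$ define $K(s):H^{1/2}\to H^{-1/2}$ by
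\[
K(s)=(2N)^{1/2}(1+r_V(s))^{-1}e^{-(a-s)N}\,\mathcal E\,e^{-(a-s)N}(1+r_V(s))^{-1}(2N)^{1/2}.
\]
The inverses are given by Neumann series, and so they are causal. By \eqref{eq:Hs},
\[
\tilde H(s)K(s)H(s)=e^{-(a-a')N}\mathcal Ee^{-(a-a')N}.
\]
Together with \eqref{eq:shift} and \eqref{eq:insert}, this gives
\begin{equation}\label{eq:target}
\|\tilde H(s)K(s)H(s)-(r_V(a')-r_U(a'))\|_{D_{k+1}}=0,\qquad s\in\mathcal S .
\end{equation}
Also, \eqref{eq:N} implies $|N|^{-1/2}e^{-\delta\Re N}\le Ck\jap{\zeta'}^{-1/2}$. Hence $H(s):L^2\to H^{1/2}$ and $\tilde H(s):H^{-1/2}\to L^2$ have norms at most $Ck$ for $s\in\mathcal S$.

Let $K^\flat(s)$ be obtained by replacing $r$ and $\mathcal E$ with $r^\flat$ and $\mathcal E^\flat$, where $r_V(s)$ is given by \eqref{eq:shift}. Then $K(s)\simeq K^\flat(s)=\Pi_{2\Omega}K^\flat(s)\Pi_{2\Omega}$. Since $|N|\le C\Omega$ for $|\zeta'|\le2\Omega$, the family $K^\flat(s)$ extends holomorphically to the complex $(c/\Omega)$-neighbourhood of $\mathcal S$, with norm at most $C\Omega\eps$ on $L^2$. By Cauchy's estimates and Bernstein's inequality, its kernel $\mathsf k(s,Y,\tilde Y)$ is of type $(C\Omega^4\eps,C\Omega)$ on $\mathcal S\times\R^6$.

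For $m\in\{4,5\}$, let $K_m(s)$ have the kernel $\frac12(\mathsf k+(-1)^m\overline{\mathsf k})$. Thus $K^\flat=K_4+K_5$.

\subsection{Division of the layer into channels}

Put $\rho=k^{-7}$. Choose $O(\rho^{-3})$ points $Y_i=(t_i,y_i)$ with $|Y_i|\le R+3$, and cutoffs $\chi_i$ supported within $\rho$ of $Y_i$, such that $\chi^\sharp=\sum_i\chi_i$ equals one near $D_k$. Let $\tilde\chi_i$ equal one on $\supp\chi_i$ and be supported within $2\rho$ of $Y_i$. We call a pair $(i,i')$ \emph{active} if
\[
t_i-t_{i'}-|y_i-y_{i'}|\ge k^{-5}.
\]
By \eqref{eq:delay}, the kernel of $K(s)$ is supported where $t-\tilde t\ge(|y-\tilde y|^2+\delta^2)^{1/2}$. On $\supp\chi^\sharp\times\supp\chi^\sharp$ this implies $t-\tilde t-|y-\tilde y|\ge ck^{-4}$. Hence $\chi_iK(s)\chi_{i'}=0$ unless the pair is active.

A \emph{channel} is a triple $\nu=(i,i',m)$ with $(i,i')$ active and $m\in\{4,5\}$. There are $O(k^{42})$ channels. We place them on interlacing sets of values of $s$. Choose $1$-periodic functions $\pi_\nu\ge0$ of mean one, and $1$-periodic functions $\tilde\pi_\nu$ equal to one on $\supp\pi_\nu$. We take all of them of type $(k^C,k^C)$, with the supports of the $\tilde\pi_\nu$ at mutual distances at least $k^{-C}$. Choose also $\beta,\tilde\beta\in C_0^\infty(\mathcal S)$ of type $(k^C,k^C)$, with $\int\beta=1$ and $\tilde\beta=1$ on $\supp\beta$. Define
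\[
\beta_\nu(s)=\beta(s)\pi_\nu(k^6\Omega s),\qquad\tilde\beta_\nu(s)=\tilde\beta(s)\tilde\pi_\nu(k^6\Omega s),\qquad\mathcal K=\sum_\nu\beta_\nu(s)\chi_iK_m(s)\chi_{i'}.
\]
The operator $\mathcal K$ acts on functions of $(Y,s)$, separately for each $s$.

\begin{lemma}\label{lem:comb}
The quantity $\|\Pi'\tilde H\mathcal KH\Pi'-(r_V(a')-r_U(a'))\|_{D_{k+1}}$ is negligible.
\end{lemma}

\begin{proof}
Let $F_\nu(s)=\tilde H(s)\chi_iK_m(s)\chi_{i'}H(s)$. Let $F_\nu^\flat$ be obtained by replacing $r,\chi_i,\chi_{i'}$ with $r^\flat,\chi_i^\flat,\chi_{i'}^\flat$. Then $F_\nu\simeq F^\flat_\nu=\Pi_{3\Omega}F_\nu^\flat\Pi_{3\Omega}$, so the projections $\Pi'$ can be dropped. Moreover, $F_\nu^\flat$ is an operator valued function of $s$ of type $(\Lambda^C,C\Omega)$.

Expand $\pi_\nu$ in its Fourier series and apply \eqref{eq:decay} to $\beta F_\nu^\flat$. We find
\[
\Big\|\int(\beta_\nu-\beta)F^\flat_\nu\,ds\Big\|\le\Lambda^C\sum_{j\neq0}e^{-c(k^6|j|)^{1/2}},
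\]
which is negligible. Summing over $\nu$, and using $K_4+K_5\simeq K$, we get
\[
\tilde H\mathcal KH=\sum_\nu\int\beta_\nu F_\nu\,ds\simeq\int\beta(s)\tilde H(s)\chi^\sharp K(s)\chi^\sharp H(s)\,ds .
\]
The claim follows from \eqref{eq:insert} and \eqref{eq:target}.
\end{proof}

We split each channel into operators of rank one by a Fourier series in $\tilde Y$:
\begin{equation}\label{eq:series}
\chi_i(Y)\mathsf k(s,Y,\tilde Y)\chi_{i'}(\tilde Y)=\sum_{l\in\Z^3}\mathsf k_{ii'l}(s,Y)\,\tilde\chi_{i'}(\tilde Y)e^{\imath l\cdot\tilde Y}.
\end{equation}
The coefficients $\mathsf k_{ii'l}$ are of type $(C\Omega^4\eps,C\Omega)$ and vanish for $Y\notin\supp\chi_i$. By \eqref{eq:decay}, the sum over $|l|>k^6\Omega$ is negligible. A \emph{relay} is a pair $g=(\nu,l)$ with $|l|\le k^6\Omega$. There are at most $\Lambda^4$ relays.

\subsection{Broken light rays}

Fix a channel $\nu=(i,i',m)$ and write $Y_i-Y_{i'}=(d_0,d')$. Choose unit vectors $\omega_1,\omega_2,\omega_3\in\R^2$ with sum zero and $d'=|d'|\omega_1$. Put $\bfv_j=(1,\omega_j)$. Then
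\[
Y_i-Y_{i'}=u_1\bfv_1+u_2\bfv_2+u_3\bfv_3,\qquad u_1=\frac{d_0+2|d'|}3,\quad u_2=u_3=\frac{d_0-|d'|}3,
\]
and all $u_j\ge k^{-5}/3$. So $Y_{i'}$ is joined to $Y_i$ by a light ray with two corners. Let $\psi_1$ and $\psi_2$ be cutoffs equal to one within $k^{-6}$ of the first and the second corner, respectively, and supported within $2k^{-6}$ of it.

The operators $X_j=T+\omega_j\cdot\nabla_y$ have the inverses
\[
X_j^{-1}F(Y)=\int_0^\infty e^{-u}F(Y-u\bfv_j)\,du,
\]
of norm at most one on every Sobolev space. Since $|\det(\bfv_1,\bfv_2,\bfv_3)|=3\sqrt3/2$ and $\rho=o(k^{-6})$, a linear change of variables shows that
\begin{equation}\label{eq:kernel}
X_3^{-1}\psi_2X_2^{-1}\psi_1X_1^{-1}\ \text{ has the kernel }\ \frac{2}{3\sqrt3}\,e^{-(t-\tilde t)}\ \text{ on }\supp\tilde\chi_i\times\supp\tilde\chi_{i'}.
\end{equation}

When $m=5$ we insert one more function on the first leg, in order to obtain imaginary kernels. Take a function of $t$ of type $(k^C,k^C)$, with integral one, supported within $k^{-6}$ of $t_{i'}+u_1/2$. Let $\psi_0$ be its product with a cutoff that equals one within $3k^{-6}$ of the midpoint of the first leg and is supported within $4k^{-6}$ of it. Then $\psi_0$ has integral one along each ray from $\supp\tilde\chi_{i'}$ in the direction $\bfv_1$. Hence
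\begin{equation}\label{eq:psi0}
\psi_1X_1^{-1}\psi_0X_1^{-1}\tilde\chi_{i'}=\psi_1X_1^{-1}\tilde\chi_{i'}.
\end{equation}

Let $\ell_j=(1,-\omega_j)$. Define covectors $h_0=h_m=0$ and
\[
(h_1,\dots,h_{m-1})=\begin{cases}(\ell_1,\ell_2,\ell_3),&m=4,\\(\ell_1/6,\ell_1,\ell_2,\ell_3),&m=5.\end{cases}
\]
For $0<j<m$ we write $h_j^0>0$ for the time component of $h_j$, and $X_{(j)}$ for the one of $X_1,X_2,X_3$ that has the same index as the $\ell$ in $h_j$. We put $h_0^0=h_m^0=0$. The differences
\[
\bff_{\nu,j}=h_j-h_{j-1},\qquad j=1,\dots,m,
\]
satisfy the conditions in Definition \ref{def:piece}, and they sum to zero.

\begin{lemma}\label{lem:res}
There are numbers $\alpha_g\in[\Lambda^{200},2\Lambda^{200}]$, one for each relay $g=(\nu,l)$, with the following property. If integers $n_{g,j}$ satisfy $\sum_{g,j}|n_{g,j}|\le5$, then either
\[
\Big|\sum_{g,j}n_{g,j}\alpha_g\bff_{\nu,j}\Big|\ge\Lambda^3,
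\]
or $n_{g,j}$ is independent of $j$ for every $g$.
\end{lemma}

\begin{proof}
Consider one relay, and integers with $\sum_j|n_j|\le5$. For $m=4$ and $m=5$, the sum $\sum_jn_j\bff_{\nu,j}$ equals, respectively,
\[
\sum_{j=1}^3(n_j-n_{j+1})\ell_j\qquad\text{and}\qquad\Big(\frac{n_1+5n_2}6-n_3\Big)\ell_1+(n_3-n_4)\ell_2+(n_4-n_5)\ell_3 .
\]
It vanishes only if all $n_j$ are equal. Indeed, in the second case $n_3=n_4=n_5\in\{0,\pm1\}$, and then $n_1+5n_2=6n_3$ forces $n_1=n_2=n_3$. When the sum does not vanish, its length is at least $c$, as $(\ell_1,\ell_2,\ell_3)$ is a rotation of a fixed basis.

We now choose the $\alpha_g$ one at a time. When a relay $g$ is added, there are at most $C\Lambda^{20}$ families of integers to consider. If $n_{g,j}$ is independent of $j$, then $g$ contributes nothing to the sum, and the alternative is inherited from the earlier relays. Each of the other families excludes an interval of values of $\alpha_g$ of length at most $C\Lambda^3$. These intervals cannot cover $[\Lambda^{200},2\Lambda^{200}]$.
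\end{proof}

\subsection{Definition of the layer}

Set
\[
c_m=-\prod_{j=1}^m(h^0_{j-1}+h^0_j)\prod_{j=1}^{m-1}(2\imath h_j^0)^{-1}\ne0 .
\]
For a relay $g=(\nu,l)$ with $\nu=(i,i',m)$, define the amplitudes
\begin{equation}\label{eq:amp}
\begin{aligned}
b_{g,1}&=\mu\,\tilde\beta_\nu(s)\,e^{-t}\tilde\chi_{i'}(Y)e^{\imath l\cdot Y},\\
b_{g,j}&=\mu\,\tilde\beta_\nu(s)\,\psi_{j+3-m}(Y),\qquad1<j<m,\\
b_{g,m}&=\frac{3\sqrt3}{4c_m\alpha_g\mu^{m-1}}\,\beta_\nu(s)\,e^t\,\mathsf k_{ii'l}(s,Y).
\end{aligned}
\end{equation}
Then put
\[
v_{\nu,j}=\sum_{|l|\le k^6\Omega}2\Re\big(b_{g,j}e^{\imath\alpha_g\bff_{\nu,j}\cdot Y}\big),\qquad I=\sum_\nu\sum_{j<m}v_{\nu,j},\qquad Z=\sum_\nu v_{\nu,m}.
\]
Only $Z$ depends on $V$ and $U$. The amplitudes with $j<m$ are of type $(k^C\mu,k^C\Lambda)$, and $b_{g,m}$ is of type $(k^C\Lambda^4\eps\mu^{1-m}/\alpha_g,\,k^C\Lambda)$. By \eqref{eq:scales}, each $v_{\nu,j}$ is a piece of level $k+1$. The total weight is at most $\Lambda^C\mu\le\eps^{1/20}$, and
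\begin{equation}\label{eq:sizes}
\|I\|_{C^1}\le\Lambda^C\mu,\qquad\|Z\|_{C^1}\le\Lambda^C\mu^6 .
\end{equation}

The pieces $v_{\nu,1},\dots,v_{\nu,m}$ of one channel are supported in consecutive time intervals, separated by at least $k^{-6}$. Pieces of different channels are separated in $s$ by at least $k^{-C}\Lambda^{-1}\ge\Lambda_{k+1}^{-1}$. All the new pieces are supported in $\{s\in\mathcal S\}$, and hence at distance at least $\delta$ from the old ones. This proves (i) and (ii) of Proposition \ref{prop:step}. It also shows that $V+I\in\mathcal A_{k+1}$.

\subsection{The reflection produced by the layer}

\begin{lemma}\label{lem:main}
As operators on $L^2(\R^3)$,
\[
r_{V+I+Z}(a')-r_{V+I}(a')=-\Pi'\tilde H\mathcal KH\Pi'+O(\eps\Lambda^{-2}).
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:low} at level $k+1$, we may multiply the left side by $\Pi'$ on both sides, with a negligible error. Expand it by \eqref{eq:add} into monomials in $I$ and $Z$. Every monomial contains $Z$. By \eqref{eq:sizes}, those containing $Z$ at least twice, or $I$ at least five times, have total norm at most
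\[
C\big(\|Z\|_{C^1}^2+\|Z\|_{C^1}\|I\|_{C^1}^5\big)\le\Lambda^C\mu^{11}\le\eps\Lambda^{-2}.
\]
In the remaining monomials, write each factor $I$ or $Z$ as a sum of the functions $b_{g,j}e^{\imath\alpha_g\bff_{\nu,j}\cdot Y}$ and their conjugates. We obtain at most $\Lambda^C$ terms. Each has at most five such factors, exactly one of which comes from $Z$. For a given term, let $n_{g,j}$ be the number of occurrences of $b_{g,j}$ minus the number of occurrences of $\overline{b_{g,j}}$.

\emph{Non-resonant terms.} Replace $r$ by $r^\flat$ in \eqref{eq:GH}, and each amplitude $b$ by $b^\flat$. The error is negligible. The modified term shifts tangential frequencies by
\[
\sum n_{g,j}\alpha_g\bff_{\nu,j}+O(\Lambda^2).
\]
As $\Omega_{k+1}\le\Lambda^2$, the two projections $\Pi'$ annihilate it in the first case of Lemma \ref{lem:res}.

\emph{Resonant terms.} In the second case of Lemma \ref{lem:res}, let $g$ be the relay to which the factor from $Z$ belongs. Then $n_{g,j}=n_{g,m}=\pm1$ for all $j$. This accounts for $m\ge4$ factors. Further factors would have to form conjugate pairs or complete relays, and there is no room for either. So the term contains each amplitude of $g$ once, or each conjugate amplitude once, and nothing else.

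These amplitudes have disjoint supports, so the quadratic part of $W$ does not contribute. As $G$ is causal, they must act in the order $1,\dots,m$. After the above replacements, the $j$th factor $G$ acts on a function with tangential spectrum within $O(\Lambda^2)$ of $\pm\alpha_gh_j$. Such a function is annihilated by $r^\flat\tilde E_a^-$, so $G$ may be replaced by $G_0$. Up to a negligible error, the resonant terms are therefore $-\Pi'\tilde HQ_g^\pm H\Pi'$, where
\[
Q_g^+=W_m(-G_0)W_{m-1}\cdots(-G_0)W_1,\qquad W_j=\imath(v_jT+Tv_j),\quad v_j=b_{g,j}e^{\imath\alpha_g\bff_{\nu,j}\cdot Y},
\]
and $Q_g^-$ is defined in the same way with $\overline{v_j}$ in place of $v_j$.

\emph{Geometric optics.} Write $\alpha=\alpha_g$, $b_j=b_{g,j}$ and $e_j=e^{\imath\alpha h_j\cdot Y}$. Then $e_0=e_m=1$, and
\begin{align*}
e_j^{-1}W_je_{j-1}&=-\alpha(h^0_{j-1}+h^0_j)b_j+\imath(b_jT+Tb_j),\\
e_j^{-1}P_0e_j&=2\imath\alpha h_j^0X_{(j)}+P_0,\qquad0<j<m .
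\end{align*}
The symbol of $X_{(j)}$ has modulus at least one. By \eqref{eq:p}, $|p(\zeta+\alpha(h_j,0))|\ge c\alpha/\jap\zeta$. It follows that the symbol of
\[
e_j^{-1}G_0e_j-(2\imath\alpha h_j^0X_{(j)})^{-1}
\]
is $O(\alpha^{-2}\jap\zeta^3)$. Multiplying out, we lose at most $17$ derivatives, and we obtain
\begin{equation}\label{eq:wkb}
Q_g^+=c_m\alpha\,b_mX_{(m-1)}^{-1}b_{m-1}\cdots X_{(1)}^{-1}b_1+O\Big(\prod_{j=1}^m\|b_j\|_{C^{20}}\Big)
\end{equation}
as operators $H^{20}(\R^4)\to L^2(\R^4)$. The same formula holds for $Q_g^-$, with $-\alpha$ and $\overline{b_j}$ in place of $\alpha$ and $b_j$.

The product of norms in \eqref{eq:wkb} is at most $\eps\Lambda^{105}/\alpha$. Replace $r$ by $r^\flat$ in $H$, again with a negligible error, and multiply by a cutoff in $s$ that is supported in $(a',a)$ and equals one on $\mathcal S$. By \eqref{eq:Hs}, $H\Pi'$ then maps $L^2(\R^3)$ to $H^{20}(\R^4)$ with norm at most $C\Omega_{k+1}^{20}\le\Lambda^{41}$. Also $\tilde H$ is bounded on $L^2(\R^4)\subset\mathcal H^-$. So the remainders of all the relays contribute at most
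\[
C\Lambda^4\cdot\Lambda^{41}\cdot\eps\Lambda^{105-200}\le\eps\Lambda^{-2}.
\]

By \eqref{eq:kernel}, \eqref{eq:psi0} and \eqref{eq:amp}, the main term of $Q_g^+$ acts separately for each $s$, with the kernel
\[
\tfrac12\,\beta_\nu(s)\,\mathsf k_{ii'l}(s,Y)\,\tilde\chi_{i'}(\tilde Y)e^{\imath l\cdot\tilde Y}.
\]
Since $-c_m/\overline{c_m}=(-1)^m$, the kernel of the main term of $Q_g^-$ is $(-1)^m$ times the complex conjugate of this. By \eqref{eq:series}, the main terms of all the relays sum to $\mathcal K$, up to a negligible error.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
It remains to prove (iii). By \eqref{eq:lip} and \eqref{eq:sizes},
\[
\|r_{V+I}(a')-r_{U+I}(a')-(r_V(a')-r_U(a'))\|_{D_{k+1}}\le\Lambda^C\mu\eps\le\eps\Lambda^{-2}.
\]
Combining this with Lemmas \ref{lem:comb} and \ref{lem:main} gives
\[
\|r_{V+I+Z}(a')-r_{U+I}(a')\|_{D_{k+1}}\le C\eps\Lambda^{-2}\le\eps\,e^{-2k-1}=\eps_{k+1}.\qedhere
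\]
\end{proof}

\section{From the layers to the source-to-solution map}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:half}]
We begin with the first operator in \eqref{eq:ops}. Choose $k_0$ so large that Proposition \ref{prop:step} holds for $k\ge k_0$, and that
\[
a_{k_0}+\delta_{k_0}\le s_0,\qquad\Lambda_{k_0}\ge R,\qquad\sum_{k\ge k_0}\eps_k^{1/20}\le w_0/4 .
\]
The function $q$ is a piece of level $k_0$, with $\bff=0$ and weight $\eps_*\Lambda_{k_0}$. Take $\eps_*$ so small that this weight is at most $w_0/4$ and $\|r_q(a_{k_0})\|\le\eps_{k_0}$. Starting from $V_{k_0}=q$ and $U_{k_0}=0$, Proposition \ref{prop:step} yields
\[
V_{k+1}=V_k+I_k+Z_k,\qquad U_{k+1}=U_k+I_k,\qquad\|r_{V_k}(a_k)-r_{U_k}(a_k)\|_{D_k}\le\eps_k .
\]

For every $j$, the series $\sum_k\Lambda_k^{C(j+1)}\eps_k^{1/10}$ converges. Hence $V_k$ and $U_k$ converge in $C^\infty$ to real functions $V$ and $U$, supported in $\{|x|\le4R+20,\ s\ge0\}$. They belong to $\mathcal U$ if $k_0$ is large and then $\eps_*$ is small. The layers lie in $\{0<s<s_0\}$, and $U=\sum_kI_k$ does not depend on $q$.

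Let $f\in C_0^\infty(\mathcal O_R)$. By \eqref{eq:GV} and \eqref{eq:insert},
\[
\|(G_{V_k}-G_{U_k})f\|_{L^2(\mathcal O_R)}\le C\|r_{V_k}(a_k)-r_{U_k}(a_k)\|_{D_k}\|f\|_{L^2}\le C\eps_k\|f\|_{L^2}.
\]
Letting $k\to\infty$ gives $G_Vf=G_Uf$ in $\mathcal O_R$, as required.

For the second operator in \eqref{eq:ops}, $W_V$ is multiplication by $V$. Sections \ref{sec:prelim} and \ref{sec:low} apply unchanged. In Section \ref{sec:layer} the kernel $\mathsf k$ is now real, because $V$ and $U$ are real and $N(-\zeta')=\overline{N(\zeta')}$. So $K_5=0$, and we omit the channels with $m=5$. We have $e_j^{-1}W_je_{j-1}=b_j$, and \eqref{eq:wkb} becomes
\[
Q_g^+=-(2\imath\alpha)^{-3}\,b_4X_3^{-1}b_3X_2^{-1}b_2X_1^{-1}b_1+O\Big(\alpha^{-4}\prod_{j=1}^4\|b_j\|_{C^{20}}\Big).
\]
The kernel of $Q_g^-$ is the complex conjugate of that of $Q_g^+$. Accordingly, we replace $c_4\alpha_g$ by $-(2\imath\alpha_g)^{-3}$ in \eqref{eq:amp}. This multiplies $b_{g,4}$ by at most $\Lambda^C$, so the bounds on the weights and \eqref{eq:sizes} still hold. The main term has the same kernel as before, and the remainder is again $O(\eps\Lambda^{105}/\alpha)$. The rest of the proof is the same.
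\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Uniqueness for $\kappa\ne0$ is \cite[Theorem 1]{CLOP}. Let $\kappa=0$. After a spatial rotation, $x_0=(t_0,0,0,\epsilon_0+2s_0)$ with $s_0>0$. Put $y=(x^1,x^2)$ and $s=x^3-\epsilon_0$. Choose a real function $q_0$ of type $(1,\lambda)$ for some $\lambda$, compactly supported in $\{s>s_0\}$, with $\p_sq_0(x_0)\ne0$. Take $R$ so large that $\mho\subset\mathcal O_R$ and that Theorem \ref{thm:half} applies to $q=\eps_*q_0$. Set
\[
A=\imath V\,dt\otimes\id,\qquad B=\imath U\,dt\otimes\id .
\]
Then $L_A=L_B$ on smooth sources, and by density on all sources. Near $x_0$ we have $B=0$ and $F_A=\imath\,dq\wedge dt\otimes\id$. Thus $F_A(x_0)\neq0=F_B(x_0)$. A gauge transformation conjugates the curvature, so $A$ and $B$ are not gauge equivalent in $\mathbb D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:metric}]
We keep the coordinates and the function $q_0$ of the previous proof. Choose smooth real functions $\varphi_1,\varphi_2$ on $\R$ that vanish near $-\infty$, such that $\supp\varphi_2'\subset(-\infty,0)$ and $w=\varphi_1(t-s)\varphi_2(s)$ equals one near $\overline{\mathbb D}$. Then $w=0$ for $t\ll0$, and $\Box w$ is supported in $\{s<0\}\setminus\overline{\mathbb D}$. Multiply $\Box w$ by a compactly supported cutoff that equals one near $J^-(\overline{\mathbb D})\cap\supp w$. We get a real $F\in C_0^\infty(\{s<0\})$ that vanishes in $\mathbb D$ and whose free retarded solution equals one in $\mathbb D$.

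Apply Theorem \ref{thm:half} to $\Box+V$, with $R$ so large that also $\supp F\subset\mathcal O_R$. Write $V_1=V$ and $V_2=U$, and let $c_j$ be the retarded solution of $(\Box+V_j)c_j=F$. Then $c_1=c_2$ in $\mho$. If $\mathcal U$ is small enough, energy estimates give $c_j\ge1/2$ in $\mathbb D$.

Let $g_j$ be $c_j^2$ times the Minkowski metric. Since $(\Box+V_j)c_j=0$ in $\mathbb D$,
\[
\Box_{g_j}\phi=c_j^{-3}(\Box+V_j)(c_j\phi)\quad\text{in }\mathbb D .
\]
As $\mathbb D$ is causally convex, the two source-to-solution maps on $\mho$ agree.

An isometry $(\mathbb D,g_1)\to(\mathbb D,g_2)$ is a conformal map of a connected open subset of Minkowski space. By Liouville's theorem it is real analytic. If it is the identity on $\mho$, it is therefore the identity on $\mathbb D$. Then $c_1=c_2$, and so $V_1=V_2$ in $\mathbb D$. This is false near $x_0$.
\end{proof}

\end{document}
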